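\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathcal Z}
\newcommand{\A}{\mathcal A}
\renewcommand{\P}{\mathbb P}
\newcommand{\sgn}{\operatorname{sgn}}

\title{How to agree without secrets: asynchronous Byzantine agreement against general adversaries at polynomial cost}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider Byzantine agreement among $n$ players in an asynchronous network. The adversary sees everything, has unlimited computing power and corrupts players adaptively, the only restriction being that the corrupted set belongs to a given family $\Z$. Agreement is impossible if three members of $\Z$ cover all players. For every other family, however large, we construct an error-free protocol with expected latency $O(n^4)$ and expected communication polynomial in $n$. To our knowledge, no unconditionally secure protocol with polynomial communication was known in this generality, even with private channels. In the classical case of at most $f<n/3$ corruptions, a variant of the protocol has expected latency
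\[O(n^2\log^2 n)\]
and uses polynomial local computation; the best previous bound for $n=3f+1$ was $\tilde O(n^{12})$. The players run a single random walk, and an identity for the square of the walk shows that it cannot be confined for long without leaving statistical evidence against a corrupted player.
\end{abstract}

\section{Introduction}

A group of players who must reach a common decision over a network with unbounded delays cannot do so deterministically if even one of them may fail, see \cite{FLP}. The usual remedy is to toss a coin together. If the players can keep secrets, then each can commit to a contribution before seeing the others. Without secrets, a dishonest player can wait for the honest contributions and cancel them. The remaining defence is statistical: cancelling many fair coins requires behaviour that a fair coin would rarely show.

Such evidence is hard to act on. Two players may be suspiciously correlated without any indication of which one is reacting to the other, and a delayed message may make the evidence look different to different observers. Existing protocols rely on the honest players being a large majority, so that some of them can be sacrificed. When failures are correlated, however, for instance through shared operators or software, the sets that may fail are not described by their size, and they may contain most of the players. In this paper we treat every pattern of failures for which agreement is possible at all.

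\subsection{Mathematical problem formulation}

There are $n\geq2$ players, each with an input in $\{-1,1\}$ and a source of independent fair signs. Any two are connected by a channel that identifies the sender. An \emph{adversary structure} is a non-empty family $\Z$ of sets of players which is closed under taking subsets. Throughout, we assume the condition
\begin{equation}\label{Q3}
Z_1\cup Z_2\cup Z_3\neq\{1,\dots,n\}\quad\text{for all }Z_1,Z_2,Z_3\in\Z,
\end{equation}
known as $Q^3$, without which agreement is impossible (see \cite{FM,HM}). The \emph{threshold structure}, consisting of all sets of size at most $f$, satisfies \eqref{Q3} exactly when $n>3f$.

The adversary is computationally unbounded and observes all messages, all internal states and every sign as soon as it is drawn. It chooses when messages are delivered. It may also take control of a player at any moment, as long as the set of corrupted players belongs to $\Z$. Players who are never corrupted are \emph{honest}, and messages between honest players must eventually arrive.

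\begin{definition}[Byzantine agreement]
A protocol solves Byzantine agreement if the following hold against every adversary.
\begin{itemize}
\item[(i)] No two honest players decide different values.
\item[(ii)] If all honest players have input $v$, then none of them decides $-v$.
\item[(iii)] With probability one, all honest players decide.
\end{itemize}
The \emph{latency} is the time of the last honest decision, where all players start at time $0$, local computation is instantaneous, and time is scaled so that no message between honest players takes more than one unit. \emph{Communication} refers to messages sent by honest players.
\end{definition}

\begin{remark}\label{quorum}
The complement of a member of $\Z$ is called a \emph{quorum}. The honest players form a quorum, and every set outside $\Z$ contains an honest player. By \eqref{Q3}, any two quorums share an honest player, the honest members of a quorum form a set outside $\Z$, and the set of honest players is not a union of two members of $\Z$.
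\end{remark}

Our main result is Theorem~\ref{main} in Section~\ref{sec:general}, which gives expected latency $O(n^4)$ and polynomial communication for every $\Z$ satisfying \eqref{Q3}. For threshold structures, Theorem~\ref{threshold} in Section~\ref{sec:threshold} lowers the expected latency to $O(n^2\log^2n)$. All implied constants are absolute.

\subsection{Literature review}

Byzantine agreement was introduced in \cite{PSL}. For threshold structures, the protocols of Ben-Or \cite{BO} and Bracha \cite{B} work in the present model, but their expected latency is exponential when $f$ is proportional to $n$. King and Saia \cite{KS} obtained the first polynomial bounds: $\tilde O(n^{5/2})$ for $f<n/400$ with exponential local computation, and $O(n^3)$ for $f$ below roughly $10^{-9}n$ with polynomial computation. Huang, Pettie and Zhu reached $f<n/4$ in \cite{HPZ1} and $f<n/3$ in \cite{HPZ2}. The latency in \cite{HPZ2} is $\tilde O(n^4/\epsilon^8)$ for $n=(3+\epsilon)f$, which is $\tilde O(n^{12})$ for $n=3f+1$. Theorem~\ref{threshold} improves on each of these polynomial bounds. For recent progress on the synchronous version of the model, see \cite{E}.

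General adversary structures were studied by Hirt and Maurer \cite{HM}, whose protocols are in general exponential in $n$. For synchronous networks, Fitzi and Maurer \cite{FM} gave an agreement protocol that is polynomial in $n$ for every $\Z$ satisfying \eqref{Q3}. For asynchronous networks, Choudhury \cite{C} obtained almost sure termination under \eqref{Q3} with expected latency $O(n^2)$, extending the threshold result of \cite{ADH}. That protocol is built on secret sharing, which requires private channels and for which shares of polynomial size are not known for general structures. Theorem~\ref{main} has a larger latency, but it needs no privacy and its communication bound does not depend on $\Z$. Lower bounds on communication for general structures and long inputs are proved in \cite{MW}.

Several of our ingredients are borrowed. Reliable broadcast and the validation of messages are due to Bracha \cite{B}, and messages that name their causal past are used, e.g., in \cite{KKNS}. Reaching consensus by one random walk with deterministic slopes near its ends is an idea of Aspnes \cite{A}, who built on \cite{AH} and treated crash failures. Having each coin acknowledged before the next is tossed comes from \cite{KS}. Testing pairs of players for correlation, and removing players along a matching, come from \cite{HPZ1,HPZ2}. Recording pairs that contain a corrupted player is known as dispute control \cite{BH}, and waiting for a quorum to report identical information goes back to \cite{ABDPR}. The new elements are tests that separate reactions to earlier coins from correlations between concurrent coins, and a deterministic bound on the length of the walk which remains valid while the set of active players keeps changing.

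We do not claim that our exponents are optimal. Moreover, for general $\Z$ the local computation is polynomial in $n$ and the number of maximal sets of $\Z$, and we do not know whether a membership test for $\Z$ would suffice.

\section{Applications of reliable broadcast}\label{sec:broadcast}

Each player issues a numbered sequence of \emph{posts}. A post contains counters $(c_1,\dots,c_n)$ which declare that its \emph{past} consists of the first $c_j$ posts of each player $j$. We write $a<b$ if $a$ is in the past of $b$. A finite set of posts is \emph{closed} if it contains the past of each of its members. To be \emph{legal}, a post must have a closed past in which the posts of its author are exactly the earlier ones. Further conditions for legality are given below, and they depend only on the post and its past.

Posts are distributed by Bracha's method. The author sends the post to everyone, and for each author and number, an honest player acts as follows.
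\begin{itemize}
\item She sends \textsc{echo} to everyone for the first post received from the author, once she has accepted its past and found the post legal.
\item She sends \textsc{ready} to everyone for the first post for which she has \textsc{echo} from a quorum, or \textsc{ready} from a set outside $\Z$.
\item She \emph{accepts} a post once she has \textsc{ready} for it from a quorum and has accepted its past.
\end{itemize}

\begin{lemma}\label{rb}
\begin{itemize}
\item[(i)] Honest players never accept different posts with the same author and number. An accepted post is legal, and if its author is honest then she issued it.
\item[(ii)] A post accepted by an honest player at time $t$ is accepted by all honest players by time $t+2$.
\item[(iii)] If an honest player issues a legal post at time $t$, having accepted its past, then all honest players accept it by time $t+4$.
\end{itemize}
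\end{lemma}

\begin{proof}
We use Remark~\ref{quorum}. The first honest player to send \textsc{ready} for a post has echoes from a quorum. Two quorums share an honest player, who echoes only once. Hence all honest \textsc{ready} messages for a given author and number name the same post, and an honest player has echoed it. This gives (i). In (ii), a set of honest players outside $\Z$ has sent \textsc{ready} by time $t$, so all honest players do so by time $t+1$. The same holds for every post in the past, and (ii) follows. In (iii), all honest players send \textsc{echo} by time $t+2$, by (ii), and hence \textsc{ready} by time $t+3$.
\end{proof}

From now on, all posts considered are accepted by some honest player at some time. They are partially ordered by $<$, and two distinct posts are \emph{concurrent} if neither is in the past of the other.

The first post of a player has an empty past and contains her \emph{input}. Every later post is either a \emph{note}, which has no content, or a \emph{move} $a$, which carries a value $x_a$ with $|x_a|\leq1$. The previous and the next move of the same player, when they exist, are denoted by $a^-$ and $a^+$. For a set $V$ of posts, $S(V)$ is the sum of the values of the moves in $V$, and $y_a$ is the value of $S$ on the past of the post $a$. A \emph{cut} is a finite set of moves that contains every move in the past of each of its members.

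In Section~\ref{candidate} we assign to each closed set $V$ a \emph{state} $s(V)$ in a partially ordered set, in such a way that
\begin{equation}\label{mono}
s(V)\leq s(V')\quad\text{whenever $V'$ contains all inputs and moves of $V$.}
\end{equation}
The state $s(a)$ of a post is the state of its past. A \emph{witness} for a move $b$ is a post $m<b$ such that $s(m)=s(b)$ and, if $b^-$ exists, $b^-<m$. A move is legal only if
\begin{equation}\label{W}
\text{the authors of its witnesses form a quorum.}
\end{equation}

\begin{lemma}\label{order}
Let $a$ and $b$ be moves.
\begin{itemize}
\item[(i)] The states $s(a)$ and $s(b)$ are comparable.
\item[(ii)] If $a^+$ and $b^+$ exist, then $a<b^+$ or $b<a^+$.
\item[(iii)] If $a^+$ exists and $s(a^+)<s(b)$, then $a<b$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{W}, any two moves have witnesses $m$ and $m'$ with a common author, so that $m\leq m'$ or $m'\leq m$. For the moves $a,b$, this and \eqref{mono} give (i). For the moves $a^+,b^+$ we get $a<m\leq m'<b^+$ or $b<m'\leq m<a^+$, which is (ii). For the moves $a^+,b$ in (iii) we have $s(m)<s(m')$, which excludes $m'\leq m$. Thus $a<m<m'<b$.
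\end{proof}

\begin{lemma}\label{cuts}
Let $U$ and $U'$ be cuts.
\begin{itemize}
\item[(i)] If $U\setminus U'$ contains two moves of one player, then $|U'\setminus U|\leq n$. In particular, one of the two differences has at most $n$ elements.
\item[(ii)] If $|U|>n$, then some move in $U$ has all but at most $2n$ elements of $U$ in its past.
\item[(iii)] There are at most $2n|U|$ unordered concurrent pairs in $U$.
\end{itemize}
\end{lemma}

\begin{proof}
If (i) fails, then there are moves $a,a^+\in U\setminus U'$ and $b,b^+\in U'\setminus U$. Lemma~\ref{order}(ii) gives $a\in U'$ or $b\in U$, a contradiction.

List $U$ in a linear order extending $<$, and suppose that $b,b^+\in U$. If $a^+$ is listed before $b$, then $a<b^+$ by Lemma~\ref{order}(ii). Thus, among the moves of any one player that are listed before $b$, only the last can be missing from the past of $b^+$.

For (ii), let $b$ be the last listed move with $b^+\in U$. Each player has at most one move listed after $b$, so the past of $b^+$ misses at most two moves per player.

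For (iii), charge each concurrent pair to the member whose predecessor is listed later. A missing predecessor counts as listed first, and ties are broken arbitrarily. If $\{a,b^+\}$ is charged to $b^+$, then $a$ is either the last move of its author before $b$ or the first one after $b$. A first move is charged only for pairs of first moves. Hence each move is charged at most $2n$ times.
\end{proof}

\section{A protocol for general adversaries}\label{sec:general}

Section~\ref{derive} motivates the protocol, and Section~\ref{candidate} defines it. The estimates are proved in Section~\ref{properties} and combined in Section~\ref{verification}.

\subsection{Deriving a candidate protocol}\label{derive}

Apart from the identity \eqref{square}, this subsection is heuristic and is not used in the proofs.

The moves form a walk whose position different players know up to an error of order $n$. Following \cite{A}, we let them add fair signs while the position is near the origin, push outwards once it is a large multiple of $n$, and decide a little further out. This rules out conflicting decisions. It does not matter if the adversary biases the walk, so its only way to do harm is to keep the walk confined.

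Expanding the square, we have for every cut $U$ that
\begin{equation}\label{square}
S(U)^2=\sum_{a\in U}x_a^2+2\sum_{a\in U}x_ay_a+2\sum_{\substack{\{a,b\}\subseteq U\\ \text{concurrent}}}x_ax_b.
\end{equation}
If the walk stays confined for $F\gg n^2$ steps, then the last two sums must cancel the first, which is about $F$. Split the second sum by players and the third by pairs of players. The share of an honest player, or of an honest pair, is a martingale. If all shares had the size typical of such martingales, then Lemma~\ref{cuts}(iii) and the Cauchy--Schwarz inequality would bound both sums by about $\sqrt{n^3F}$. Once $F\gg n^3$, some player or pair must therefore stand out. We record it as a \emph{dispute}.

Discarding both members of each dispute might remove all honest players. Instead, we guess a set $Z\in\Z$ that meets every dispute, and let only the players outside $Z$ move. Even if the guess is wrong, some of them are honest, so the walk continues. Since they have no disputes among themselves, confining the walk produces a new dispute, and this can happen only $O(n^2)$ times. If no set in $\Z$ meets every dispute, then a test has given a false alarm, and we relax all tests.

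\subsection{The candidate protocol}\label{candidate}

Let
\[A:=16n,\qquad L:=19n,\qquad \eta:=\frac1{32n}.\]
A move with value $\pm1$ is a \emph{toss}, and one with value $\pm\eta$ is a \emph{push}.

\paragraph{Committees.}
A \emph{dispute} is a set of one or two players. A family $D$ of disputes is \emph{admissible} if some set in $\Z$ meets all its members. In that case, the \emph{committee} $I(D)$ is the complement of the first such set in a fixed list of the maximal sets of $\Z$. In Sections~\ref{candidate} and \ref{properties} we use only the following properties.
\begin{itemize}
\item[(C1)] Subfamilies of admissible families are admissible, and $D$ is admissible whenever some set in $\Z$ meets all its members.
\item[(C2)] No member of $D$ is a subset of $I(D)$.
\end{itemize}

\paragraph{States.}
A state is a triple $s=(\sigma,p,D)$, where $\sigma\subseteq\{-1,1\}$, the \emph{tolerance} $p$ is a positive integer, and $D$ is admissible. Its committee is $I(s):=I(D)$. We write $(\sigma,p,D)\leq(\sigma',p',D')$ if $\sigma\subseteq\sigma'$ and, in addition, either $p<p'$, or $p=p'$ and $D\subseteq D'$. The components and the committee of $s(a)$ are denoted by $\sigma(a)$, $p(a)$, $D(a)$ and $I(a)$.

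Two concurrent moves are \emph{linked} if they can be named $a$ and $b$ so that $s(a)\leq s(b)$ and the author of $a$ belongs to $I(b)$.

We define $s(V)$ by induction on the size of the closed set $V$, so the states of the posts in $V$ are already known. Let $a_1<a_2<\cdots$ and $b_1<b_2<\cdots$ be the tosses in $V$ of two distinct players $i$ and $j$. Let $N_{ij}(k,l)$ be the number of linked pairs $(a_u,b_v)$ with $u\leq k$ and $v\leq l$, and let $\beta_{ij}(k,l)$ be the sum of $-x_{a_u}x_{b_v}$ over these pairs. For a tolerance $p$, put $\theta_k:=p+\log(nk)$, and let $D_p(V)$ consist of the disputes produced by the following tests.
\begin{itemize}
\item[(T1)] Include $\{i\}$ if, for some $k$,
\[-\sum_{u\leq k}x_{a_u}y_{a_u}>\frac k8+20A^2\theta_k.\]
\item[(T2)] Include $\{i\}$ if, for some $j$ and some $h\leq k$, the set $E=\{a_u:h\leq u\leq k,\ j\in I(a_u)\}$ satisfies
\[|S(E)|>\sqrt{10|E|\theta_k}.\]
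\item[(T3)] Include $\{i,j\}$ if, for some $k$ and $l$,
\[\beta_{ij}(k,l)>\frac{N_{ij}(k,l)}{32n}+2400\,n\,\theta_{kl}^2,\]
where the index $kl$ is the product of $k$ and $l$.
\end{itemize}
Now set $s(V):=(\sigma,p,D_p(V))$. Here $\sigma$ is the set of values $v$ such that the players who have input $v$ in $V$ form a set outside $\Z$, and $p$ is the least tolerance for which $D_p(V)$ is admissible. It exists because $D_p(V)$ is empty for large $p$. Both $\sigma$ and each $D_p(V)$ grow with the set of inputs and moves in $V$, so \eqref{mono} follows from (C1).

\paragraph{Legal posts.}
In addition to the conditions of Section~\ref{sec:broadcast}, we require the following. The past of a note must contain an input or a move that is not in the past of the author's previous post. For a move $a$, the author must belong to $I(a)$, we must have $\sigma(a)\neq\emptyset$ and $|y_a|<L$, and
\begin{equation}\label{rule}
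x_a=\begin{cases}
\eta\sgn(y_a)&\text{if }|y_a|\geq A,\\
\eta v&\text{if }|y_a|<A\text{ and }\sigma(a)=\{v\},\\
-1\text{ or }1&\text{otherwise.}
\end{cases}
\end{equation}

\paragraph{Honest behaviour.}
An honest player issues her input at time $0$. She is \emph{idle} whenever she has accepted her own latest post. When idle, she takes the set of all posts she has accepted as the past of a new post. She issues a move if this is legal, drawing a fresh fair sign in the last case of \eqref{rule}. Otherwise she issues a note if this is legal, and otherwise she waits until she has accepted more posts.

She decides $v\in\{-1,1\}$ as soon as she accepts a post $a$ with $vy_a\geq L$. After that she issues no posts, but she still sends \textsc{echo} and \textsc{ready} messages.

\subsection{Properties of the candidate protocol}\label{properties}

We begin by showing that decisions are always correct. A move $a$ with $|\sigma(a)|=1$ is called an \emph{opening move}.

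\begin{proposition}\label{safe}
\begin{itemize}
\item[(i)] Every cut $U$ satisfies $|S(U)|\leq21n$.
\item[(ii)] There are at most $672n^2$ opening moves, and they all have the same value.
\item[(iii)] If all honest players have input $v$, then none of them decides $-v$.
\item[(iv)] No two honest players decide different values.
\end{itemize}
\end{proposition}

\begin{proof}
Since $|y_a|<19n$ for every move, (i) follows from Lemma~\ref{cuts}(ii).

By Lemma~\ref{order}(i), all opening moves have the same set $\sigma(a)=\{v\}$, and by \eqref{mono} every move in the past of an opening move is an opening move. Induction and \eqref{rule} show that they all have value $\eta v$. By (i) there are at most $21n/\eta=672n^2$ of them. In the situation of (iii), the players with input $-v$ form a set in $\Z$. Then every move is an opening move with value $\eta v$, which proves (iii).

If (iv) fails, then there are cuts with $S(U)\geq L$ and $S(U')\leq-L$. By Lemma~\ref{cuts}(i) and symmetry we may assume that $|U\setminus U'|\leq n$, so that the cut $W=U\cap U'$ has $S(W)\geq A+2n$. Call a move in $U'\setminus W$ \emph{leading} if it is the first move of its author outside $W$. We claim that all other moves in $U'\setminus W$ are positive.

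Let $b$ be such a move, let $P$ be the cut of moves in its past, and assume the claim for the moves in $P$. The cut $P\cup\{b\}$ contains two moves of one player outside $W$, so $|W\setminus P|\leq n$ by Lemma~\ref{cuts}(i). The negative moves in $P\setminus W$ are leading, so there are at most $n$ of them. Hence $y_b=S(P)\geq S(W)-2n\geq A$, and $x_b=\eta$ by \eqref{rule}. This proves the claim. It gives $S(U')\geq S(W)-n>0$, a contradiction.
\end{proof}

The next two lemmas deal with the last sum in \eqref{square}. Note that the tosses of a player that are concurrent with a given move are consecutive among her tosses.

\begin{lemma}\label{window}
Let $a$ be a move of player $i$, and let $B$ be a set of consecutive tosses of another player, all concurrent with $a$. Then the set of members of $B$ that are linked to $a$ differs from $\{b\in B:i\in I(b)\}$ in at most one element.
\end{lemma}

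\begin{proof}
If $s(b)\geq s(a)$, then $b$ is linked to $a$ exactly when $i\in I(b)$. By Lemma~\ref{order}(i), the remaining members of $B$ have $s(b)<s(a)$. If $b<b'$ were two of these, then $s(b^+)\leq s(b')<s(a)$, and Lemma~\ref{order}(iii) would give $b<a$.
\end{proof}

For a cut $U$, let $s_1<\dots<s_K$ be the distinct states of its moves, and let
\[R(U):=\sum_{u=2}^{K}|I(s_{u-1})\setminus I(s_u)|\]
be the number of exits from the committee.

\begin{lemma}\label{unlinked}
The sum of $x_ax_b$ over the concurrent pairs in $U$ that are not linked is at least $-42nR(U)$.
\end{lemma}

\begin{proof}
Such a pair can be named so that $s(a)<s(b)$ and the author $i$ of $a$ is outside $I(b)$. Let $s_u,\dots,s_w$ be the maximal run of consecutive states that contains $s(b)$ and whose committees omit $i$. Since $i\in I(a)$, we have $s(a)<s_u$. In particular, the run begins with an exit of $i$. By Lemma~\ref{order}(iii), $a$ is the last move of $i$ in $U$ with state below $s_u$, so $a$ is determined by this exit.

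For fixed $i$ and a fixed run, the moves $b$ paired with $a$ in this way are exactly those in $U_w\setminus U_{u-1}$, where
\[U_h:=\{c\in U:s(c)\leq s_h\text{ and }a\not\leq c\}.\]
Each $U_h$ is a cut. By Proposition~\ref{safe}(i), the exit therefore contributes $x_a(S(U_w)-S(U_{u-1}))\geq-42n$.
\end{proof}

We can now bound the length of the walk. The bound is deterministic, and it holds regardless of who is corrupted.

\begin{proposition}\label{length}
If all moves in a cut $U$ have tolerance at most $q\geq1$, then
\[|U|=O\big(n^3(q+\log n)^2+nR(U)\big).\]
\end{proposition}

\begin{proof}
Let $F=|U|\geq1$, let $F_i$ be the number of tosses of $i$ in $U$, and put $\theta=q+\log(nF^2)$. Every $\theta_k$ and $\theta_{kl}$ used below is at most $\theta$. We estimate the terms of \eqref{square}.

\emph{Single moves.} A toss has $x_a^2=1$. An opening move has $x_ay_a\geq0$, and any other push has $2x_ay_a\geq2\eta A=1$. Hence
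\begin{equation}\label{e1}
\sum_{a\in U}x_a^2+2\sum_{\text{pushes}}x_ay_a\geq F-672n^2.
\end{equation}
If $a$ is the last toss of $i$ in $U$, then $i\in I(a)$, so $\{i\}\notin D(a)$ by (C2). Thus the first $F_i-1$ tosses of $i$ pass (T1) and (T2) at tolerance $p(a)$. Using (T1) and $|y_a|<A$, and summing over $i$, we get
\begin{equation}\label{e2}
2\sum_{\text{tosses}}x_ay_a\geq-\frac F4-O(n^3\theta).
\end{equation}

\emph{Linked pairs containing a push.} By Lemma~\ref{cuts}(iii), their total contribution to \eqref{square} is at least
\begin{equation}\label{e3}
-2\eta\cdot2nF=-\frac F8.
\end{equation}

\emph{Linked pairs of tosses.} Fix players $i\neq j$ who have such a pair in $U$. Let $a=a_k$ and $b=b_l$ be their last tosses that occur in such a pair, so that $\beta_{ij}(F_i,F_j)=\beta_{ij}(k,l)$. We may assume that $s(b)\leq s(a)$. Since $a$ is linked to a toss $b'\leq b$ of $j$, both $i$ and $j$ belong to $I(a)$. By (C2), $\{i,j\}\notin D(a)$.

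Suppose that $k,l\geq2$. If $s(b)<s(a)$, then $b^-<a$ by Lemma~\ref{order}(iii). If $s(b)=s(a)$, then $b^-<a$ or $a^-<b$ by Lemma~\ref{order}(ii). In either case, some move with state $s(a)$ has both $a_{k-1}$ and $b_{l-1}$ in its past. By (T3), therefore,
\[\beta_{ij}(k-1,l-1)\leq\frac{N_{ij}(F_i,F_j)}{32n}+2400n\theta^2.\]
This is also true if $k=1$ or $l=1$, when the left-hand side is zero.

The remaining terms of $\beta_{ij}(k,l)$ pair $a$ with tosses among $b_1,\dots,b_l$, or $b$ with tosses among $a_1,\dots,a_{k-1}$. By Lemma~\ref{window}, the tosses paired with $a$ differ in at most one element from a set of the kind considered in (T2). After removing the last toss of $j$ in $U$, that set passes the test. These terms thus add up to at most $\sqrt{10F_j\theta}+2$, and in the same way the terms containing $b$ add up to at most $\sqrt{10F_i\theta}+2$.

Now sum over all pairs of players. We have $\sum_{i<j}N_{ij}(F_i,F_j)\leq2nF$ by Lemma~\ref{cuts}(iii), and $\sum_i\sqrt{F_i}\leq\sqrt{nF}$. The contribution to \eqref{square} is consequently at least
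\begin{equation}\label{e4}
-\frac F8-2\sqrt{10n^3\theta F}-O(n^3\theta^2)\geq-\frac{3F}8-O(n^3\theta^2).
\end{equation}

\emph{Conclusion.} Inserting \eqref{e1}--\eqref{e4} and Lemma~\ref{unlinked} into \eqref{square}, and using $S(U)^2\leq(21n)^2$, we find that
\[\frac F4\leq O(n^3\theta^2)+84nR(U)=O\big(n^3(q+\log n)^2+n^3\log^2F+nR(U)\big).\]
If $F$ exceeds a sufficiently large constant times $n^4$, then the term $n^3\log^2F$ can be absorbed into the left-hand side. Otherwise $\log F=O(\log n)$. The claim follows in both cases.
\end{proof}

Randomness enters only in the next result. Call a tolerance $p$ \emph{sound} in an execution if, for every closed set $V$, each member of $D_p(V)$ contains a player who is not honest. Let $p^*$ be the least sound tolerance. By (C1), every state in the execution has tolerance at most $p^*$.

\begin{proposition}\label{sound}
For every adversary and every $p\geq1$, we have $\P(p^*>p)\leq e^{-p}n^{-3}$.
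\end{proposition}

\begin{proof}
We bound the probability that $p$ is not sound. Let $\xi_1,\xi_2,\dots$ be the signs drawn by players who are uncorrupted at the time, in the order in which they are drawn. If each $z_t$ is determined before $\xi_t$ is drawn and $\lambda>0$, then $\exp(\lambda\sum_{t\leq T}z_t\xi_t-\frac{\lambda^2}2\sum_{t\leq T}z_t^2)$ is a supermartingale. By the maximal inequality for non-negative supermartingales,
\begin{equation}\label{ville}
\P\Big(\sum_{t\leq T}z_t\xi_t>\frac\lambda2\sum_{t\leq T}z_t^2+\frac r\lambda\text{ for some }T\Big)\leq e^{-r}.
\end{equation}
The past of an honest toss is fixed before its sign is drawn. The same is then true of its position $y_a$, its committee and its links to tosses drawn earlier. In the applications below, $z_t=0$ for signs that do not enter the test, and also once a tested player has been corrupted.

For (T1), take $z_t=-y_a$ for the tosses $a$ of player $i$, with $\lambda=1/(4A^2)$ and $r=5\theta_1$. Since $|y_a|<A$, the probability that (T1) ever names an honest player is at most $ne^{-5\theta_1}=e^{-5p}n^{-4}$.

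For (T2), fix $i$ and $j$. The tosses $a$ of $i$ with $j\in I(a)$ are selected before their signs are drawn. As long as $i$ is uncorrupted, they therefore form an initial segment of a sequence of independent fair signs. A non-empty set $E$ in (T2) is a block of this sequence ending at some position $v\leq k$, and $v$ blocks end at position $v$. By Hoeffding's inequality, the probability that (T2) ever names an honest player is at most
\[n^2\sum_{v\geq1}2ve^{-5\theta_v}\leq3e^{-5p}n^{-3}.\]

For (T3), fix $i,j,k,l$, write $\theta=\theta_{kl}$, and consider only the first $k$ tosses of $i$ and the first $l$ tosses of $j$. When one of them is drawn, let $N_t$ be the number of those drawn earlier that are linked to it, and let $-z_t$ be the sum of their values. Suppose that $i$ and $j$ are honest and make all these tosses. Then
\[\beta_{ij}(k,l)=\sum_tz_t\xi_t,\qquad N_{ij}(k,l)=\sum_tN_t.\]
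If, in addition, (T2) never names an honest player, then Lemma~\ref{window} shows for $N_t\geq1$ that
\[|z_t|\leq\sqrt{10(N_t+1)\theta}+1\leq\sqrt{30N_t\theta},\]
so that $\sum_tz_t^2\leq30\theta N_{ij}(k,l)$. In that case, the inequality in (T3) implies the event in \eqref{ville} with $\lambda=1/(480n\theta)$ and $r=5\theta$. These events have total probability at most
\[\binom n2\sum_{k,l\geq1}e^{-5\theta_{kl}}\leq e^{-5p}n^{-3}.\]
The three bounds add up to at most $5e^{-5p}n^{-3}\leq e^{-p}n^{-3}$.
\end{proof}

Finally, we show that the walk keeps moving. Let $\A_t$ be the closed set of posts accepted by at least one honest player by time $t$.

\begin{lemma}\label{progress}
Let $t\geq4$. If $s(\A_t)=s(\A_{t+20})=s$ and no honest player has decided by time $t+20$, then every honest member of $I(s)$ issues a move during $[t,t+16]$.
\end{lemma}

\begin{proof}
Suppose that an honest player $i\in I(s)$ does not. Let $B$ consist of the inputs and moves in $\A_t$, together with the last move issued by $i$ before time $t$, if there is one. By Lemma~\ref{rb}, every honest player has accepted $B$ by time $t+4$ and is idle at some moment in $[t+4,t+8]$. At that moment, either her latest post has $B$ in its past, or a note is legal and she issues a post with $B$ in its past. These posts have state $s$ by \eqref{mono}, and $i$ accepts them by time $t+12$.

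Let $V$ be the set accepted by $i$ at a moment in $[t+12,t+16]$ when she is idle. Then $s(V)=s$, and a move of $i$ with past $V$ would have a witness from every honest player. Moreover, $\A_t$ contains all honest inputs, so $\sigma\neq\emptyset$ by Remark~\ref{quorum}. Since $i$ does not move, we must have $|S(V)|\geq L$. But then she either issues a note with past $V$, or her latest post already has all moves of $V$ in its past. In both cases she decides by time $t+20$, a contradiction.
\end{proof}

\subsection{A verification theorem for general adversaries}\label{verification}

\begin{theorem}\label{main}
{\bf (Verification.)} For every adversary structure $\Z$ satisfying \eqref{Q3}, the protocol of Section~\ref{candidate} solves Byzantine agreement with expected latency $O(n^4)$. The honest players send an expected $O(n^7)$ messages and $O(n^8\log n)$ bits. Their expected local computation is polynomial in $n$ and the number of maximal sets of $\Z$.
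\end{theorem}

\begin{proof}
Decisions are correct by Proposition~\ref{safe}. By Proposition~\ref{sound}, $p^*$ is almost surely finite, and each of its moments is bounded independently of $n$, $\Z$ and the adversary.

{\bf Number of moves.}
There are $n(n+1)/2$ possible disputes, so a strictly increasing sequence of states with tolerances at most $p^*$ has length at most
\[K^*:=2+p^*\Big(\frac{n(n+1)}2+1\Big).\]
Hence $R(U)\leq nK^*$ for every cut $U$. Every finite set of moves is contained in a cut, so Proposition~\ref{length} shows that the total number $F$ of moves is $O((p^*)^2n^4)$.

{\bf Communication and computation.}
Each note adds an input or a move to the past of its author, so a player has at most $F+n$ notes. There are thus $O(n(F+n))$ posts. An honest player sends \textsc{echo} or \textsc{ready} for a given author and number only if the preceding posts of that author have been accepted by an honest player. Therefore the honest players send
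\begin{equation}\label{messages}
O\big(n^3(F+n)\big)
\end{equation}
messages, each of $O(n\log(F+n))$ bits. A state, and hence the legality of a post, can be computed in time polynomial in $n$, $F$, $p^*$ and the number of maximal sets of $\Z$. Taking expectations gives the stated bounds.

{\bf Termination and latency.}
The bounds so far use no assumption on delays. Almost surely the honest players send finitely many messages, so the delays between them have a finite maximum, and time can be scaled as in the definition of latency.

Let $g$ be the least number of honest players in any of the committees $I(s(\A_t))$. Since these are quorums, $g\geq1$. Consider the intervals $[4+20r,24+20r]$, $r=0,1,\dots$, that end before the first honest decision. The state $s(\A_t)$ changes in at most $K^*$ of them. In each of the others, at least $g$ new moves are issued by Lemma~\ref{progress}. After the first honest decision, all honest players decide within two units of time by Lemma~\ref{rb}(ii). Consequently they all decide, and the latency is
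\begin{equation}\label{latency}
O(K^*+F/g).
\end{equation}
This is $O((p^*)^2n^4)$, which completes the proof.
\end{proof}

\begin{remark}
The players can also be made to halt, at a constant additional latency, by the usual final exchange. A player announces her decision to everyone, decides $v$ if a set outside $\Z$ has announced $v$, and halts when a quorum has announced. Once an honest player halts, Remark~\ref{quorum} shows that all honest players decide and halt within two units of time.
\end{remark}

\section{A faster protocol for threshold adversaries}\label{sec:threshold}

In this section, $\Z$ consists of all sets of at most $f$ players, where $n>3f$.

\subsection{Derivation of a candidate committee}

The proof of Theorem~\ref{main} loses a factor of $n$ in two places. One new dispute may replace almost the whole committee, and a committee may contain very few honest players. For threshold structures, both losses are avoided by removing the players of a greedy matching.

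Call a family $D$ of disputes \emph{admissible} if it does not have $f+1$ pairwise disjoint members. Fix an ordering of all possible disputes. Go through the members of $D$ in this order, and keep each one that is disjoint from those already kept. Let $I(D)$ be the set of players who belong to no kept dispute. The protocol is otherwise that of Section~\ref{candidate}.

\subsection{Properties of the candidate committee}

Conditions (C1) and (C2) clearly hold, so all results of Section~\ref{properties} remain valid.

\begin{lemma}\label{greedy}
Let $D\subseteq D'$ be admissible.
\begin{itemize}
\item[(i)] The committee $I(D)$ contains an honest player. If every member of $D$ contains a player who is not honest, then $I(D)$ contains more than $n/3$ honest players.
\item[(ii)] We have $|I(D)\setminus I(D')|\leq2|D'\setminus D|$.
\end{itemize}
\end{lemma}

\begin{proof}
At least $n-f$ players are honest, and at most $f$ disputes are kept. These cover at most $2f$ honest players, and at most $f$ under the additional assumption. Since $n-3f\geq1$ and $n-2f>n/3$, this proves (i).

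For (ii), it suffices to consider $D'=D\cup\{e\}$. Run the two selections side by side, and follow the symmetric difference of the two sets of covered players. It is empty before $e$ is examined, and it has at most two elements immediately afterwards. A later dispute that is kept in both runs, or in neither, leaves it unchanged. A dispute kept in only one run contains a player who was covered only in the other run. That player leaves the symmetric difference, and at most one player enters it. Its size therefore never exceeds two.
\end{proof}

\subsection{Verification for threshold adversaries}

\begin{theorem}\label{threshold}
{\bf (Verification.)} For all $n>3f$, the protocol of this section solves Byzantine agreement against $f$ adaptive corruptions. Its latency is $O(n^2\log^2n)$, both in expectation and with probability at least $1-n^{-3}$. The honest players send an expected $O(n^6\log^2n)$ messages, and their expected local computation is polynomial in $n$.
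\end{theorem}

\begin{proof}
Decisions are correct by Proposition~\ref{safe}. Along an increasing sequence of states, Lemma~\ref{greedy}(ii) allows at most $n(n+1)$ exits while the tolerance stays fixed, and there are at most $n$ exits each time it increases. Hence $R(U)=O(p^*n^2)$ for every cut $U$. By Proposition~\ref{length}, the total number of moves is
\[F=O\big(n^3(p^*+\log n)^2\big).\]
By Lemma~\ref{greedy}(i) we have $g\geq1$. The proofs of termination and of \eqref{messages} and \eqref{latency} therefore apply without change, and the message bound follows.

If $p^*=1$, which has probability at least $1-n^{-3}$, then every state has tolerance $1$ and this tolerance is sound. Lemma~\ref{greedy}(i) then gives $g>n/3$, so the latency is $O(n^2\log^2n)$ by \eqref{latency}. By Proposition~\ref{sound}, the other executions contribute at most
\[\sum_{p\geq2}e^{-(p-1)}n^{-3}\cdot O\big(n^3(p+\log n)^2\big)=O(\log^2n)\]
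to the expected latency.

Finally, admissibility can be checked by computing a maximum matching, after replacing each dispute $\{i\}$ by an edge from $i$ to a new vertex. All other computations are polynomial in $n$, $F$ and $p^*$.
\end{proof}

\begin{remark}
A player who leaves the committee is not banned, since a later dispute may change the matching and bring her back. This is what allows the committee to be a function of the current disputes alone. The players never have to agree on the order in which the disputes arose.
\end{remark}

\end{document}
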